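% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}

\document

\topmatter
\title
Complex horospherical transform on semisimple symmetric spaces
\endtitle

\abstract We define a horospherical Cauchy transform, with values in
$\bar\partial$-cohomology, on semisimple symmetric spaces of any rank
and signature. Its inversion formula reproduces the whole discrete
spectrum and contains the same differential operator as on compact
spaces. It gives explicit projections on all discrete series and a
product formula for the norms of the Flensted-Jensen functions.
\endabstract
\endtopmatter

The method of horospheres of Gelfand and Graev reduces harmonic
analysis to integral geometry and a commutative Fourier transform. On
real semisimple groups and pseudo-Riemannian symmetric spaces it is
adapted only to the most continuous spectrum, and Gelfand asked for a
version which includes the discrete series. Gindikin proposed to use
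Cauchy kernels of complex horospheres that have no real points. He
carried this out for $SL(2;\Bbb R)$ \cite{Gi00}, the sphere
\cite{Gi05}, compact symmetric spaces \cite{Gi06} and, with Kr\"otz
and \'Olafsson, the holomorphic discrete series \cite{GKO06}. All these
discrete series consist of highest weight representations. In general
the required horospheres do not exist: on the hyperboloid
$x_1^2+x_2^2+x_3^2-x_4^2=1$ every horosphere $x_1+ix_2=p$ has real
points. According to \cite{Gi20} the general transform should take
values in $\bar\partial$-cohomology, but we know of no construction.

In this note we construct such a transform for every semisimple
symmetric pair with discrete series, and invert it on the whole
discrete spectrum. A horosphere which meets the space may still miss a
large submanifold of it. Integrating the Cauchy kernel over such
submanifolds we get a closed form, which represents a cohomology class
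in the language of \cite{EGW95,BEG05}.

The inversion formula also adds to the harmonic analysis. The discrete
series were found by Flensted-Jensen \cite{FJ80} and by Oshima and
Matsuki \cite{OM84}; the Plancherel theorem \cite{De98,BS05} takes
their $L^2$-norms as given. As far as we know, explicit formulas were
available only for special classes: groups, spaces of rank one, the
spaces $G_{\Bbb C}/G_{\Bbb R}$ (see the introduction to \cite{BS05}),
and the holomorphic discrete series \cite{Kr01,KO02}. We compute the
orthogonal projection on every discrete series, with no largeness
condition on its parameter.

\medskip

Let $G$ be a real form of a simply connected complex semisimple group
$G_{\Bbb C}$, $\sigma$ an involution of $G$, and $\theta$ a Cartan
involution commuting with it. Put $H=G^\sigma$, $K=G^\theta$,
$L=K\cap H$, and write $\frak g=\frak h+\frak q=\frak k+\frak p$. Our
space is
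$$X=G/H=G\cdot o\subset G_{\Bbb C}/H_{\Bbb C}.$$
It has a discrete spectrum if and only if some maximal abelian subspace
$\frak t$ of $\frak q$ lies in $\frak k$ \cite{FJ80,OM84}. We fix such
a $\frak t$ and put $\frak a=i\frak t$, $T=\exp\frak t$,
$A=\exp\frak a$. Let $M_L$ be the centralizer of $T$ in $L$.

Let $G^d$ be the real form with Lie algebra
$\frak k\cap\frak h+i(\frak p\cap\frak h)+i(\frak k\cap\frak q)+
\frak p\cap\frak q$, and let $K^d=G^d\cap H_{\Bbb C}$,
$H^d=G^d\cap K_{\Bbb C}$. Then $X^d=G^d\cdot o=G^d/K^d$ is a Riemannian
symmetric space with Cartan subspace $\frak a$. With
$Y_0=\exp(\frak p\cap\frak q)\cdot o$ we have
$$X=K\times_LY_0,\qquad X^d=H^d\times_LY_0.$$
If $f\in C^\infty(X)$ is $K$-finite, then $k\mapsto f(ky)$ extends
holomorphically to $K_{\Bbb C}$, and restriction to $H^d$ gives a
function $f^d$ on $X^d$. This duality commutes with $\frak g_{\Bbb C}$
and with the invariant differential operators \cite{FJ80}.

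Let $\Sigma$ and $\Sigma_K$ be the roots of $\frak a$ in
$\frak g_{\Bbb C}$ and $\frak k_{\Bbb C}$, counted with multiplicities,
and $W$ the Weyl group of $\Sigma$. Fix $\Sigma_K^+$, with half-sum
$\rho_K$ and chamber $A_K^+$. The transform will have one component for
each positive system $\Sigma^+\supset\Sigma_K^+$. To such a system
belong the half-sum $\rho$, the chamber $A^+$, the simple roots
$\alpha_1,\dots,\alpha_r$ and the subgroups $N,\bar N\subset G^d$. Put
$$\delta(a)=\prod_{\alpha\in\Sigma^+}(a^\alpha-a^{-\alpha}),\qquad
\delta_K(a)=\prod_{\alpha\in\Sigma_K^+}(a^\alpha-a^{-\alpha}).$$
Compact groups have total mass 1. We normalize the invariant measure on
$X^d$, and an $L$-invariant measure $dy$ on $Y_0$, by
$$\int_{X^d}F=\int_{K^d\times A^+}F(ka^{-1}o)\,\delta(a)\,dk\,da
=\int_{L\times A_K^+\times Y_0}F(lb^{-1}y)\,\delta_K(b)\,dl\,db\,dy.
\tag1$$
On $X$ we put $\int_Xf\,dx=\int_{K\times Y_0}f(ky)\,dk\,dy$. This
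measure is $G$-invariant, because the two fibrations have the same
Jacobian at $\exp Z\cdot o$: the determinant of
$\cosh\operatorname{ad}Z$ on $\frak k\cap\frak q$ times that of
$\sinh\operatorname{ad}Z/\operatorname{ad}Z$ on $\frak p\cap\frak q$.

The characters of $T$ trivial on $T\cap L$ form the lattice $\Lambda$
spanned by the fundamental spherical weights $\mu_1,\dots,\mu_r$. In
the representation with highest weight $\mu_j$ take a highest vector
$v_j$ and an $H_{\Bbb C}$-fixed covector $v_j^*$ with
$\langle v_j^*,v_j\rangle=1$. As in \cite{Gi06,GKO06}, the complex
horospheres are parameterized by the orbit $\Xi=G_{\Bbb C}\zeta_0$ of
$\zeta_0=(v_1,\dots,v_r)$. The horosphere $\Cal H(\zeta)$ is given by
the equations $\Delta_j(\cdot,\zeta)=1$, where
$$\Delta_j(g\cdot o,g'\zeta_0)=\langle v_j^*,g^{-1}g'v_j\rangle.$$
For $\nu=\sum\nu_j\mu_j$ we write $\Delta^\nu=\prod\Delta_j^{\nu_j}$.
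The torus $TA$ acts on $\Xi$ from the right, and
$\Delta_j(x,\zeta a)=a^{\mu_j}\Delta_j(x,\zeta)$. For $g\in G^d$ we
have $\langle v_j^*,gv_j\rangle=\|gv_j\|>0$, in the norm invariant
under the compact form with $\|v_j\|=1$.

Let $A_>=\{a\in A;\ a^{\mu_j}>1\text{ for all }j\}$ and
$\Xi_+=G\zeta_0A_>$. This domain in $\Xi$ is fibered over the open
orbit $\Omega=G/Z_G(T)$ in the flag manifold $\Xi/TA$. The submanifolds
over which we integrate are the translates of
$$Y=TY_0\subset X.$$
It is closed and has codimension $s=\dim L/M_L$.

\proclaim{Lemma 1} We have $|\Delta_j(y,\zeta_0)|\ge1$ on $Y$. Hence
for $g\in G$, $a\in A_>$ the horosphere $\Cal H(g\zeta_0a)$ has no
points on $gY$.\endproclaim

\demo{Proof} For $y=t\exp Z\cdot o$ we have
$|\Delta_j(y,\zeta_0)|^2=(e^{-2Z}v_j,v_j)$. The element
$Z\in\frak p\cap\frak q$ is Hermitian and is a sum of root vectors, so
$(Zv_j,v_j)=0$. Now apply Jensen's inequality.\qed\enddemo

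Let $\Pi$ be the set of strictly dominant elements of
$2\rho_K-\rho+\Lambda$. It has the form
$\lambda_0+\sum\Bbb Z_{\ge0}\mu_j$. Our Cauchy kernel is
$$C(x,\zeta)=\frac{\Delta^{-\lambda_0-\rho}(x,\zeta)}
{\prod_j(1-\Delta_j(x,\zeta)^{-1})}
=\sum_{\lambda\in\Pi}\Delta^{-\lambda-\rho}(x,\zeta),
\qquad|\Delta_j|>1.$$
The exponents may be half-integers, and $Y$ may fail to be
coorientable. These two ambiguities cancel. Take the branch of $C$
which is positive on $Y_0\times\zeta_0A_>$, orient the normal space
$(\frak k\cap\frak q)/\frak t$ at $o$, and continue both to the
covering $T\times Y_0$ of $Y$. A deck transformation $m\in T\cap L$
multiplies each of them by $m^{2\rho_K}=\pm1$, so their product is
defined on $Y$. An element of $M_L$ multiplies this product by its
determinant on $(\frak k\cap\frak q)/\frak t\cong\frak l/\frak m_L$.
Our functions and forms on $\Xi_+$ take values in the flat line bundle
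given by this sign.

For $f\in C_c^\infty(X)$ we define the {\it horospherical transform} by
$$\hat f(g\zeta\,|\,g;Z_1,\dots,Z_s)=\int_Yf(gx)\,C(x,\zeta)\,
(Z_1\wedge\dots\wedge Z_s)\rfloor dx.\tag2$$
Here $g\in G$, and the $Z_i\in\frak g$ act as vector fields on $X$. By
Lemma 1 the integrand has no singularities if $\zeta$ is close enough
to $\zeta_0A_>$.

Thus $\hat f$ is an $s$-form on $U=G/TM_L$, whose coefficients at the
class of $g$ are holomorphic near $g\zeta_0A_>$. It is closed: for a
fixed horosphere it is the integral, along the fibers of
$G\times_{TM_L}Y\to U$, of the pull-back of the form $fC\,dx$, which
has top degree on $X$. The map $f\mapsto\hat f$ commutes with $G$. The
series for $C$ gives
$$\hat f=\sum_{\lambda\in\Pi}\hat f_\lambda,$$
where the coefficients of $\hat f_\lambda$ lie in the sheaf
$\Cal O_\lambda$ on $\Omega$ of holomorphic functions homogeneous of
degree $-\lambda-\rho$. By the Poincar\'e lemma with parameters, forms
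on $U$ with such germs as coefficients are a fine resolution of the
inverse image of $\Cal O_\lambda$. The fibers of $U\to\Omega$ are
contractible, so we get classes
$[\hat f_\lambda]\in H^s(\Omega,\Cal O_\lambda)$. For $X=SL(2;\Bbb R)$
we have $s=0$, $Y=X$ and $C=(\Delta-1)^{-1}-\Delta^{-1}$, which is
Gindikin's kernel without its first Laurent term.

Next we describe the cycle of integration. The manifold $Y$ is the
preimage of $T\cdot o$ under $X\to K/L$. If $Z_\alpha$ is a root vector
in $\frak k_{\Bbb C}$, then the field $Z_\alpha+\sigma Z_\alpha$ at
$t^{-1}o$, translated to $o$, equals
$\frac12(t^\alpha-t^{-\alpha})(Z_\alpha-\sigma Z_\alpha)$. So there is
a generator $\bold Z$ of $\bigwedge^s(\frak l/\frak m_L)_{\Bbb C}$ for
which
$$\int_Y\phi\ \bold Z\rfloor dx=
\int_{T\times Y_0}\phi(t^{-1}y)\,\delta_K(t)\,dt\,dy.$$
Let $\beta$ run over the sums of positive roots, including 0. For
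$y\in X^d$ write the Taylor series of
$\Delta^{-\lambda-\rho}(y,\bar n\zeta_0)$ at $\bar n=e$ as
$\sum_\beta P_{\lambda,\beta}(y,\bar n)$. Here $P_{\lambda,\beta}$ is a
polynomial on $\bar N$ of weight $\beta$, that is, it is multiplied by
$b^\beta$ under $\bar n\mapsto b^{-1}\bar nb$. Then
$$\Delta^{-\lambda-\rho}(b^{-1}y,\bar n\zeta_0)=
\sum_\beta b^{-\lambda-\rho-\beta}P_{\lambda,\beta}(y,\bar n)\tag3$$
for $b\in A$ and, if $\lambda\in\Pi$, for $b\in T$. Hence for $k\in K$
$$\gathered
\hat f(k\bar n\zeta_0a\,|\,k;\bold Z)=
\sum_{\lambda\in\Pi}p_{\lambda,k}(\bar n)\,a^{-\lambda-\rho},\\
p_{\lambda,k}(\bar n)=\sum_\beta\int_{T\times Y_0}f(kt^{-1}y)\,
\delta_K(t)\,t^{-\lambda-\rho-\beta}P_{\lambda,\beta}(y,\bar n)\,dt\,dy.
\endgathered\tag4$$

From now on $f\in C_c^\infty(X)$ is $K$-finite; an arbitrary test
function is the sum of its $K$-isotypic components. Then
$f(kt^{-1}y)\delta_K(t)$ is a trigonometric polynomial in $t$ with
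spectrum in a fixed finite set. So only finitely many pairs
$(\lambda,\beta)$ contribute to (4), and (4) extends $\hat f$ to all
$\bar n\in\bar N$, $a\in A$.

For $x=ky$ with $y\in Y_0$, let $\gamma(x)\subset U\times\Xi$ consist
of the pairs $(klTM_L,\,kl\bar n\zeta_0a)$, with $l\in L$,
$\bar n\in\bar N$, $a\in A$, whose horosphere passes through $x$. This
condition means that $a^{\mu_j}=\Delta_j(l^{-1}y,\bar n\zeta_0)^{-1}$.
We put
$$\int_{\gamma(x)}\omega=\int_L\int_{\bar N}
\omega(kl\bar n\zeta_0a\,|\,kl;\bold Z)\,a^{2\rho}\,d\bar n\,dl.$$
The Haar measure $d\bar n$ is normalized so that Harish-Chandra's
function
$$c(\lambda)=\int_{\bar N}\Delta^{-\lambda-\rho}(o,\bar n\zeta_0)\,
d\bar n$$
satisfies $c(\rho)=1$. Then $a^{2\rho}d\bar n$ is the invariant
probability measure on the real horospheres of $X^d$ through $l^{-1}y$.

Let $d(\nu)$ be Weyl's polynomial, which gives the dimensions of the
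spherical representations of $G_{\Bbb C}$. Let $\Cal L$ be the
differential operator in $a$ with
$$\Cal La^\nu=d(\nu)a^\nu.$$
It is the operator of the compact case \cite{Gi06}. By the
Gindikin--Karpelevich formula and the reflection formula for $\Gamma$,
the function $1/(c(\lambda)c(-\lambda))$ is a polynomial times a
$\Lambda$-periodic function. By Vretare's formula this polynomial is
proportional to $d(\lambda-\rho)$ (see \cite{He94, Ch. III, \S9.4} and
\cite{GG13}). Therefore
$$\tau(\lambda)=d(-\lambda-\rho)\,c(\lambda)\,c(-\lambda)$$
is a $\Lambda$-periodic trigonometric function.

\proclaim{Theorem} The orthogonal projection $f_{\roman{disc}}$ of $f$
on the discrete spectrum of $L^2(X)$ is given by the inversion formula
$$f_{\roman{disc}}(x)=\sum_{\Sigma^+\supset\Sigma_K^+}
\left[\frac1{\tau(\lambda_0+\varepsilon)}
\int_{\gamma(x)}\Cal L(a^{-\varepsilon}\hat f)\right]_{\varepsilon=0}.$$
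Here $\varepsilon\in\frak a_{\Bbb C}^*$. Each integral converges if
$-\operatorname{Re}\varepsilon$ is sufficiently dominant; each bracket
continues meromorphically and is regular at $\varepsilon=0$.
\endproclaim

For the proof we average $f^d$ over large spheres in $X^d$ and compute
one coefficient of this average in two ways. The geometric computation
gives the right side, and the spectral one gives the left side.
Convolutions on $X^d$ were used earlier to construct multipliers on $X$
(see \cite{BFS97}).

We need the following standard facts on $X^d$ \cite{He84,He94}. An
invariant differential operator $D$ multiplies
$\Delta^{\lambda-\rho}(\cdot,\zeta_0)$ by a number $\chi_D(\lambda)$,
and the $\chi_D$ are exactly the $W$-invariant polynomials. A joint
eigenfunction with these eigenvalues is said to have parameter
$\lambda$. Write $\bold a(y,x)=a\in\overline{A^+}$ if the pair $(y,x)$
is $G^d$-conjugate to $(a^{-1}o,o)$. Let $\Cal M_aF(x)$ be the mean of
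$F$ over $\{y;\ \bold a(y,x)=a\}$.

\roster
\item"(i)" If $F$ has parameter $\lambda$, then
$\Cal M_aF=\varphi_\lambda(a)F$, where
$$\varphi_\lambda(\bold a(y,x))=\int_{\bar N}
\Delta^{\lambda-\rho}(y,\bar n\zeta_0)\,
\Delta^{-\lambda-\rho}(x,\bar n\zeta_0)\,d\bar n.$$
\item"(ii)" For real $\xi,\nu$ and $a\in A^+$, the quantity
$a^\rho|\varphi_{\xi+i\nu}(a)|$ is at most $e^{|\xi||\log a|}$ times a
fixed polynomial in $|\log a|$. For strictly dominant $\lambda$ we have
$a^{\rho-\lambda}\varphi_\lambda(a)\to c(\lambda)>0$ when all
$a^{\alpha_i}\to\infty$.
\item"(iii)" The series $\Phi_\lambda(a)=\sum_\beta
\Gamma_\beta(\lambda)a^{\lambda-\rho-\beta}$, $\Gamma_0=1$, is an
eigenfunction of the radial part of $D$ with eigenvalue
$\chi_D(\lambda)$. The Laplace equation determines the $\Gamma_\beta$
by a recursion with denominators
$|\beta|^2-2\langle\lambda,\beta\rangle$. So they are rational, and
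$\Phi_{-\lambda}$ is defined on $A^+$ for dominant $\lambda$.
\item"(iv)" For strictly dominant $\lambda$ the Poisson transform with
kernel $\Delta^{-\lambda-\rho}$ is injective on distributions on the
boundary $K^d\zeta_0$.
\endroster

We begin with the regularization. For a polynomial $p$ on $\bar N$ and
$x\in X^d$ put
$$\Cal P_\lambda p(x)=\frac1{c(-\lambda)}\int_{\bar N}p(\bar n)\,
\Delta^{\lambda-\rho}(x,\bar n\zeta_0)\,d\bar n.$$
The norms $\|\bar nv_j\|$ are at least 1, and their product grows at
least like a positive power of $|\log\bar n|$. So the integral
converges if $-\operatorname{Re}\lambda$ is sufficiently dominant. Let
$e_\lambda(\bar na\cdot o)=a^{-\lambda-\rho}$. We let
$\frak g_{\Bbb C}$ act on polynomials through its action on the
functions $p(\bar n)a^{-\lambda-\rho}$ on $\bar N\zeta_0A$, and denote
this action by $\pi_\lambda$.

\proclaim{Lemma 2} The quotient $\Cal P_\lambda p/e_\lambda$ is
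rational in $\lambda$ and regular at every strictly dominant $\lambda$.
For such $\lambda$ the map $\Cal P_\lambda$ commutes with
$\frak g_{\Bbb C}$, and its image lies in the
$\frak g_{\Bbb C}$-module generated by $e_\lambda$.\endproclaim

\demo{Proof} A change of variables gives $\Cal P_\lambda1=e_\lambda$.
The integrand comes from a function of degree $-2\rho$, that is, from a
density on the boundary. So integration by parts gives
$\Cal P_\lambda\pi_\lambda(Z)p=Z\Cal P_\lambda p$ if
$-\operatorname{Re}\lambda$ is sufficiently dominant.

Let $\lambda$ be strictly dominant. We claim that 1 generates all
polynomials under $\pi_\lambda$. If not, take a minimal $\beta\ne0$ for
which the generated submodule misses a polynomial of weight $\beta$.
Let $\xi\ne0$ be a functional on that weight space which vanishes on
the submodule. It is a distribution supported at $e$, and by minimality
it is $\frak n$-invariant. Its Poisson transform is $N$-invariant and,
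by (3), proportional to $\Delta^{-\lambda-\beta-\rho}(\cdot,\zeta_0)$.
Since $|\lambda+\beta|>|\lambda|$, this function has the wrong Laplace
eigenvalue. So the Poisson transform vanishes, contrary to (iv).

Thus each weight space has a basis $\pi_\lambda(u_i)1$, with $u_i$ of
that weight in the enveloping algebra of $\frak n$. By Cramer's rule
$p=\sum q_i(\lambda')\pi_{\lambda'}(u_i)1$, where the $q_i$ are
rational and regular at $\lambda'=\lambda$. Hence
$\Cal P_{\lambda'}p=\sum q_i(\lambda')\,u_ie_{\lambda'}$, and all
assertions follow by continuation.\qed\enddemo

Now substitute (4) in the inversion formula. By the periodicity of
$\tau$, the contribution of $\hat f_\lambda$ to the bracket is
$$\frac{d(-\lambda-\varepsilon-\rho)\,c(-\lambda-\varepsilon)}
{\tau(\lambda+\varepsilon)}
\int_L\Cal P_{\lambda+\varepsilon}p_{\lambda,kl}(l^{-1}y)\,dl.$$
The factor in front equals $1/c(\lambda+\varepsilon)$. So this term is
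regular at $\varepsilon=0$, with the value
$$Q_\lambda f(ky)=\frac1{c(\lambda)}
\int_L\Cal P_\lambda p_{\lambda,kl}(l^{-1}y)\,dl.\tag5$$
For $k=e$ the right side makes sense for all $y\in X^d$; we denote it
by $Q_\lambda^df(y)$. It remains to prove that
$f_{\roman{disc}}=\sum Q_\lambda f$. The next lemma connects (5) with
the series $\Phi_{-\lambda}$.

\proclaim{Lemma 3} Let $x,y$ range over a compact subset of $X^d$, and
put $z_i=b^{-\alpha_i}$ for $b\in A$. For small $z$ we have
$\bold a(b^{-1}y,x)=b\,\kappa(z)$, where $\kappa$ is holomorphic in a
fixed polydisc about $0$ and continuous in $x,y$. For strictly dominant
$\lambda$
$$\gathered
\Phi_{-\lambda}(\bold a(b^{-1}y,x))=
\sum_\beta b^{-\lambda-\rho-\beta}R_{\lambda,\beta}(y,x),\\
R_{\lambda,\beta}(y,x)=\Cal P_\lambda[P_{\lambda,\beta}(y,\cdot)](x).
\endgathered\tag6$$
The $R_{\lambda,\beta}$ are real, and symmetric on $Y_0\times Y_0$.
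\endproclaim

\demo{Proof} If $y=g'\cdot o$ and $x=g\cdot o$, then
$\bold a(b^{-1}y,x)$ is the Cartan component of $B=(g')^{-1}bg$. Its
$2\mu_j$-th power is the largest eigenvalue of $B^*B$ in the $j$-th
representation. There the operator $b^{-\mu_j}b$ is a polynomial in
$z$, equal at $z=0$ to the projection on $v_j$. So at $z=0$ the largest
eigenvalue of $b^{-2\mu_j}B^*B$ is positive and simple, and it is
holomorphic nearby. This gives $\kappa$.

Define $R_{\lambda,\beta}$ by the first line of (6), for generic
complex $\lambda$, and fix $\beta$. Take $\lambda=-\mu-\rho$ with
$\mu\in\Lambda$ sufficiently dominant. Then (3) is a finite sum, valid
on all of $\bar N$, and (i) gives
$$\varphi_{-\lambda}(\bold a(b^{-1}y,x))=c(-\lambda)\sum_{\beta'}
b^{\mu-\beta'}\Cal P_\lambda[P_{\lambda,\beta'}(y,\cdot)](x).$$
The case $x=y=o$ shows that $\varphi_{-\lambda}(a)$ is a combination of
the $a^{\mu-\beta'}$ with leading coefficient $c(-\lambda)$. The
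denominators in (iii) do not vanish for $0<\beta'\le\beta$, so these
coefficients agree with those of $c(-\lambda)\Phi_{-\lambda}$. This
proves the second line of (6) for such $\lambda$.

Each side of that line is an exponential function of $\lambda+\rho$,
independent of $\beta$, times a rational function which is 1 for
$\beta=0$. The case $\beta=0$ shows that the exponentials coincide. The
rational factors then agree on a Zariski dense set, hence everywhere.

The coefficients are real because $\Phi_{-\lambda}$ is. The map
$g\mapsto\sigma\theta(g)^{-1}$ preserves Cartan components and carries
$e^{-Z}be^{Z'}$ to $e^{-Z'}be^Z$ for $Z,Z'\in\frak p\cap\frak q$. This
gives the symmetry.\qed\enddemo

By a {\it series at infinity} we mean a finite sum of functions
$a^\nu h$, where $\nu\in\frak a^*$ and $h$ is a convergent power series
in the $a^{-\alpha_i}$. Let $\operatorname{CT}$ denote the coefficient
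of $a^0$. Fix one positive system and a strictly dominant
$\lambda\in\frak a^*$. Let $S(\lambda)$ be the set of those
$\lambda'\in W\lambda$ which belong to the set $\Pi$ of some
$\Sigma^+\supset\Sigma_K^+$.

\proclaim{Lemma 4} For $x\in X^d$, and $a$ far from the walls of $A^+$,
the mean $\Cal M_af^d(x)$ is a series at infinity. The number
$$\ell(f)=\operatorname{CT}
\big[\Cal M_af^d(x)\,\delta(a)\,\Phi_{-\lambda}(a)\big]$$
equals $c(\lambda)\sum_{\lambda'\in S(\lambda)}Q^d_{\lambda'}f(x)$.
\endproclaim

\demo{Proof} For $h\in C_c^\infty(A^+)$ formula (1) gives
$$\int_{A^+}h(a)\,\Cal M_af^d(x)\,\delta(a)\,da=
\int f^d(lb^{-1}y)\,\delta_K(b)\,h(\bold a(b^{-1}y,l^{-1}x))
\,dl\,db\,dy.$$
Only a compact set of $y$ contributes. Hence
$\bold a(b^{-1}y,l^{-1}x)$ stays at a bounded distance from the
dominant $W$-conjugate of $b$. If $h$ is supported far from the walls,
then $b$ lies deep in one of the chambers of $\Sigma$ contained in
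$A_K^+$. We compute the contribution of $A^+$. That of $wA^+$ is
obtained by replacing $\Sigma^+,\lambda$ by $w\Sigma^+,w\lambda$, which
changes neither $\Phi_{-\lambda}\circ\bold a$ nor $c(\lambda)$.

The substitution $a=b\kappa(z)$ has the form
$z_i\mapsto z_i\kappa(z)^{-\alpha_i}$. It is biholomorphic near 0,
uniformly in $l,y$, and preserves the positive orthant. The function
$f^d(lb^{-1}y)\delta_K(b)$ is a finite sum of exponentials in $b$. So
the contribution of $A^+$ to $\Cal M_af^d(x)\delta(a)$, which is the
integral over $l,y$ of $f^d(lb^{-1}y)\delta_K(b)\,db/da$, is a series
at infinity.

The substitution preserves the classes of exponents modulo the root
lattice. On the zero class $\operatorname{CT}$ is the residue of a form
along a small torus about $z=0$, and so it may be computed in the
variable $b$. By Lemma 3 the contribution of $A^+$ to $\ell(f)$ is
$$\sum_\beta\int_{L\times Y_0}\operatorname{CT}_b
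\big[f^d(lb^{-1}y)\,\delta_K(b)\,b^{-\lambda-\rho-\beta}\big]\,
R_{\lambda,\beta}(y,l^{-1}x)\,dl\,dy.$$
This vanishes unless $\lambda+\rho$ is a character of $T$, and then
$\operatorname{CT}_b$ is the integral over $b=t\in T$. For
$m\in T\cap L$ we have
$P_{\lambda,\beta}(my,\cdot)=m^\beta P_{\lambda,\beta}(y,\cdot)$. So
the change $(t,y)\mapsto(tm,my)$ multiplies the integral by
$m^{2\rho_K-\lambda-\rho}$, and the integral vanishes unless
$\lambda\in\Pi$. For $\lambda\in\Pi$ it equals
$c(\lambda)Q_\lambda^df(x)$, by (4), (5) and (6).\qed\enddemo

For the second computation we use only the general shape of the
Plancherel theorem \cite{De98,BS05}. There is a decomposition
$$f=f_{\roman{disc}}+\sum_j\int_{\frak b_j}f_{j,\nu}\,d\nu\tag7$$
with finitely many terms. They have the same $K$-types as $f$, and the
integrals converge absolutely in $C^\infty(X)$. Each $K$-isotypic part
of the discrete spectrum is finite-dimensional and is spanned by joint
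eigenfunctions with real regular parameters \cite{OM84,BS05}. We denote
by $E_\lambda f$ the component of $f_{\roman{disc}}$ with parameter
$\lambda$.

The function $f_{j,\nu}$ is an eigenfunction with parameter
$\xi_j+i\nu$, where $\frak b_j$ is a nonzero subspace of $\frak a^*$
and $\xi_j\in\frak a^*$ is orthogonal to it. Up to conjugation and the
Killing form, $\frak b_j=\frak b\cap\frak p$ and
$\xi_j\in i(\frak b\cap\frak k)$ for a $\theta$-stable Cartan subspace
$\frak b\subset\frak q$. It follows that $\xi_j$ is singular. Otherwise
$\frak b$ would be the centralizer of $\xi_j$ in $\frak q$. This
centralizer contains an $L$-conjugate of $\frak t$, so we would have
$\frak b\subset\frak k$.

\proclaim{Lemma 5} We have $\ell(f)=c(\lambda)(E_\lambda f)^d(x)$.
\endproclaim

\demo{Proof} First, $\ell(Df)=\chi_D(\lambda)\ell(f)$. Indeed, $D$ acts
on $\Cal M_af^d(x)$ by its radial part in $a$. The coefficients of the
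radial part are series at infinity, and $\operatorname{CT}$ annihilates
derivatives, so we may integrate by parts. The transpose with respect
to $\delta\,da$ is the radial part of ${}^tD$, and
$\chi_{{}^tD}(-\lambda)=\chi_D(\lambda)$.

Choose $D$ with $\chi_D(\lambda)=1$ such that $\chi_D$ vanishes at the
other parameters occurring in $f_{\roman{disc}}$, and on each space
$\xi_j+(\frak b_j)_{\Bbb C}$ which misses $W\lambda$. For the remaining
$j$ we have $|\xi_j|<|\lambda|$, since $\xi_j$ is singular and
orthogonal to $\frak b_j$. Apply $D$ to (7), pass to $X^d$ and take
means. Identify $\frak a^*$ with $\frak a$, and let
$a=a_1\exp(t\lambda)$ with $a_1\in A$ fixed and $t\to+\infty$. By (i)
and (ii),
$$a^{\rho-\lambda}\Cal M_a(Df)^d(x)\longrightarrow
c(\lambda)(E_\lambda f)^d(x).$$

By Lemma 4 the left side is a series at infinity, say
$\sum C_\nu a^\nu$. The limit exists for every $a_1$ and does not
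depend on it. Hence $C_0$ equals the limit, and $C_\nu=0$ if $\nu\ne0$
and $\langle\nu,\lambda\rangle\ge0$. In particular $C_\beta=0$ for
$\beta\ne0$. Since $a^{\lambda-\rho}\delta(a)\Phi_{-\lambda}(a)$ is a
power series in the $a^{-\alpha_i}$ with constant term 1, we get
$\ell(f)=\ell(Df)=C_0$.\qed\enddemo

Lemmas 4 and 5 give, for every real regular $\lambda$,
$$(E_\lambda f)^d=\sum_{\lambda'\in S(\lambda)}Q^d_{\lambda'}f.\tag8$$
Apply this to $f(k\,\cdot)$ at a point $y\in Y_0$ and sum over the
orbits $W\lambda$. We obtain
$f_{\roman{disc}}(ky)=\sum Q_\lambda f(ky)$, which completes the proof
of the Theorem.

\medskip

On the sphere the Fourier series of the horospherical transform gives
the decomposition into irreducible representations \cite{Gi05}. The
same holds here. The spaces $V_\lambda$ below are those of Oshima and
Matsuki, and the idea of separating them by supports on the boundary is
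theirs \cite{OM84}.

\proclaim{Proposition} The operator $Q_\lambda$ in \rom{(5)} is the
orthogonal projection on a closed invariant subspace
$V_\lambda\subset L^2(X)$. The discrete spectrum is the orthogonal sum
of the $V_\lambda$, over all $\Sigma^+\supset\Sigma_K^+$ and
$\lambda\in\Pi$. The function $Q_\lambda f$ depends only on the class
$[\hat f_\lambda]$. If $V_\lambda\ne0$, then it is irreducible, and
$[\hat f_\lambda]\mapsto Q_\lambda f$ is an isomorphism between the
$K$-finite vectors of $H^s(\Omega,\Cal O_\lambda)$ and those of
$V_\lambda$.\endproclaim

\demo{Proof} The function $e_\lambda$ is a Poisson kernel, with
strictly dominant parameter, at the boundary point fixed by $\bar N$.
By Lemma 2, $Q^d_\lambda f$ is the Poisson transform of a distribution
on the $L$-orbit of this point. Different $\Sigma^+$ give disjoint
orbits. Indeed, if $l\in L$ carries one group $\bar N$ to another, it
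does the same for $N=\sigma\bar N$. Then it normalizes $\frak a$ and
preserves $\Sigma_K^+$. Since $K$ is connected, it centralizes
$\frak a$.

By (iv), formula (8) is therefore the decomposition of
$(E_\lambda f)^d$ according to the support of its boundary
distribution. So $Q_\lambda^d$ commutes with $\frak g_{\Bbb C}$ and
vanishes on the kernel of $E_\lambda$. It also commutes with $L$, hence
with $H^d$. Thus $Q_\lambda^df=(Q_\lambda f)^d$, and $Q_\lambda$
commutes with $\frak g$ and $K$.

For a second $K$-finite test function $f'$, formulas (4)--(6) show that
$c(\lambda)(Q_\lambda f,f')$ equals
$$\sum_\beta\int f(kt^{-1}y)\,\overline{f'(ky')}\,\delta_K(t)\,
t^{-\lambda-\rho-\beta}R_{\lambda,\beta}(y,y')\,dk\,dt\,dy\,dy'.$$
This form is Hermitian, by the last assertion of Lemma 3 and the change
$(k,t)\mapsto(kt^{-1},t^{-1})$. So $Q_\lambda f$ is orthogonal to all
$f'$ with $E_\lambda f'=0$. As $E_\lambda$ has finite rank on each
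$K$-type, $Q_\lambda f$ lies in its image. Hence the $Q_{\lambda'}$ in
(8) are complementary projections in this image. Being Hermitian, they
are orthogonal projections.

Suppose that $\hat f_\lambda=d\omega$. Restrict $\omega$ to $K/TM_L$,
expand it in $\bar n$, and project the coefficients on the $K$-types of
$f$. By $T$-equivariance only finitely many weights $\beta$ remain, so
we may assume that $\omega$ is polynomial in $\bar n$. Restrict further
to $L/M_L$ and apply $\Cal P_\lambda$ at the point $l^{-1}x$. By Lemma
2 this operation commutes with $d$. It gives forms twisted by the
orientation of $L/M_L$, and Stokes' formula gives $Q_\lambda^df(x)=0$.

So a submodule of $H^s(\Omega,\Cal O_\lambda)$ maps onto the $K$-finite
vectors of $V_\lambda$. The $K$-finite part of this cohomology is the
derived functor module attached to $\Sigma^+$ and $\lambda$
\cite{Wo95}. For strictly dominant $\lambda$ that module is irreducible
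or zero \cite{Vo88}. The last assertion follows.\qed\enddemo

We can now compute formal degrees. Let $\lambda\in\Pi$, and suppose
that $\mu=\lambda+\rho-2\rho_K$ is dominant for $\Sigma_K^+$. Let
$d_K(\mu)$ be the dimension of the $L$-spherical representation of $K$
with highest weight $\mu$. Take in it a unit highest vector $v$ and a
unit $L$-fixed vector $w$ with $(w,v)>0$. The generating function of
Flensted-Jensen \cite{FJ80}, normalized by $\psi_\lambda(o)=1$, is
$$\psi_\lambda(ky)=\frac1{(w,v)}\int_L(w,klv)\,e_\lambda(l^{-1}y)\,dl.$$
Let $c_K$ be the $c$-function of $H^d/L$.

\proclaim{Corollary} The function $\psi_\lambda$ lies in $V_\lambda$,
and
$$\|\psi_\lambda\|_{L^2(X)}^{-2}=
\frac{d_K(\mu)\,c_K(\mu+\rho_K)}{c(\lambda)}.$$\endproclaim

\demo{Proof} Let $f$ be the product of $\psi_\lambda$ and a nonnegative
$K$-invariant cutoff function equal to 1 at $o$. Then
$(f,\psi_\lambda)>0$, and $f(ky)=(w,k\phi(y))$ with an $L$-equivariant
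function $\phi$. The highest term of $f(kt^{-1}y)\delta_K(t)$ is
$(w,kv)(v,\phi(y))\,t^{\lambda+\rho}$, so only $\beta=0$ contributes to
$p_{\lambda,k}$. By Lemma 3,
$R_{\lambda,0}(y,y')=e_\lambda(y)e_\lambda(y')$ on $Y_0\times Y_0$.

Put $I=\int_{Y_0}(v,\phi(y))\,e_\lambda(y)\,dy$. Formula (5) and
Schur's relations give
$$Q_\lambda f=\frac{(w,v)\,I}{c(\lambda)}\,\psi_\lambda,\qquad
(f,\psi_\lambda)=\frac I{(w,v)\,d_K(\mu)}.$$
Thus $\psi_\lambda\in V_\lambda$, and the equality
$(Q_\lambda f,\psi_\lambda)=(f,\psi_\lambda)$ gives
$\|\psi_\lambda\|^{-2}=d_K(\mu)(w,v)^2/c(\lambda)$. Finally, $(w,v)^2$
is the leading coefficient of the spherical function $(bw,w)$ of
$H^d/L$, so it equals $c_K(\mu+\rho_K)$.\qed\enddemo

All three factors are explicit products over roots. If $X$ is a group,
the numerator is the dimension of the lowest $K$-type, and $1/c(\lambda)$
is Harish-Chandra's formal degree. If $X$ is a sphere, then $c_K=c$ and
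we get the dimension of a space of spherical harmonics. In that case $Y$
is a great circle, and the spaces $H^s(\Omega,\Cal O_\lambda)$ are Serre
dual to the spaces of homogeneous polynomials in \cite{Gi05}.

On a group the Theorem leads to a reconstruction of all series. Let
$G_1$ be a real form of a simply connected complex semisimple group,
with maximal compact subgroup $K_1$, and let $f\in C_c^\infty(G_1)$ be
$K_1$-finite on both sides. For a cuspidal parabolic subgroup
$P=M_PA_PN_P$ put
$$f^P_{k,a,k'}(m)=\int_{N_P}f(kman(k')^{-1})\,dn,\qquad
k,k'\in K_1,\ a\in A_P.$$
In the representation induced from a discrete series $\xi$ of $M_P$ and
a character $a^{i\nu}$, the function $f$ acts by the kernel
$\int f^P_{k,a,k'}(m)\,\xi(m)\,a^{i\nu+\rho_P}\,dm\,da$. Let $M'$ be
the commutator subgroup of the identity component of $M_P$. Its
complexification is simply connected, $M_P=(K_1\cap M_P)M'$, and
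$\xi|_{M'}$ is a finite sum of discrete series. So these kernels involve
only the discrete parts of the functions $f^P_{k,a,k'}|_{M'}$, which the
Theorem recovers from their horospherical transforms. Harish-Chandra's
Plancherel formula \cite{HC76} then returns $f$, one series at a time.

On a general symmetric space the other series are also induced from
discrete series of smaller spaces \cite{De98,BS05}. We have not united
all series in an integral over a single cycle, as was done for
$SL(2;\Bbb R)$ in \cite{Gi00}. It would be interesting to find such a
formula, and a proof of it which does not use (7).

\Refs \widestnumber\key{EGW95}

\ref \key BEG05 \by T.Bailey, M.Eastwood, S.Gindikin \paper Smoothly
parameterized \v Cech cohomology of complex manifolds \jour J. Geom.
Anal. \vol 15 \yr 2005 \pages 9--23 \endref

\ref \key BFS97 \by E.van den Ban, M.Flensted-Jensen, H.Schlichtkrull
\paper Harmonic analysis on semisimple symmetric spaces: a survey of
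some general results \jour Proc. Sympos. Pure Math. \vol 61 \yr 1997
\pages 191--217 \endref

\ref \key BS05 \by E.van den Ban, H.Schlichtkrull \paper The Plancherel
decomposition for a reductive symmetric space I. Spherical functions
\jour Invent. Math. \vol 161 \yr 2005 \pages 453--566 \endref

\ref \key De98 \by P.Delorme \paper Formule de Plancherel pour les
espaces sym\'etriques r\'eductifs \jour Ann. of Math. \vol 147 \yr 1998
\pages 417--452 \endref

\ref \key EGW95 \by M.Eastwood, S.Gindikin, H.-W.Wong \paper
Holomorphic realization of $\bar\partial$-cohomology and constructions
of representations \jour J. Geom. Phys. \vol 17 \yr 1995
\pages 231--244 \endref

\ref \key FJ80 \by M.Flensted-Jensen \paper Discrete series for
semisimple symmetric spaces \jour Ann. of Math. \vol 111 \yr 1980
\pages 253--311 \endref

\ref \key Gi00 \by S.Gindikin \paper Integral geometry on
$SL(2;\Bbb R)$ \jour Math. Res. Lett. \vol 7 \yr 2000 \pages 417--432
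\endref

\ref \key Gi05 \by S.Gindikin \paper Complex horospherical transform on
real sphere \jour arXiv:math/0501023 \yr 2005 \endref

\ref \key Gi06 \by S.Gindikin \paper Horospherical Cauchy--Radon
transform on compact symmetric spaces \jour Mosc. Math. J. \vol 6
\yr 2006 \pages 299--305 \endref

\ref \key Gi20 \by S.Gindikin \paper Horospherical Cauchy transform on
some pseudo-hyperbolic spaces \jour SIGMA \vol 16 \yr 2020
\finalinfo paper 024 \endref

\ref \key GG13 \by S.Gindikin, R.Goodman \paper Restricted roots and
restricted form of Weyl dimension formula for spherical varieties
\jour J. Lie Theory \vol 23 \yr 2013 \pages 257--311 \endref

\ref \key GKO06 \by S.Gindikin, B.Kr\"otz, G.\'Olafsson \paper
Horospherical model for holomorphic discrete series and horospherical
Cauchy transform \jour Compos. Math. \vol 142 \yr 2006 \pages 983--1008
\endref

\ref \key HC76 \by Harish-Chandra \paper Harmonic analysis on real
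reductive groups III \jour Ann. of Math. \vol 104 \yr 1976
\pages 117--201 \endref

\ref \key He84 \by S.Helgason \book Groups and Geometric Analysis
\publ Academic Press \yr 1984 \endref

\ref \key He94 \by S.Helgason \book Geometric Analysis on Symmetric
Spaces \publ Amer. Math. Soc. \yr 1994 \endref

\ref \key Kr01 \by B.Kr\"otz \paper Formal dimension for semisimple
symmetric spaces \jour Compositio Math. \vol 125 \yr 2001
\pages 155--191 \endref

\ref \key KO02 \by B.Kr\"otz, G.\'Olafsson \paper The $c$-function for
non-compactly causal symmetric spaces \jour Invent. Math. \vol 149
\yr 2002 \pages 647--659 \endref

\ref \key OM84 \by T.Oshima, T.Matsuki \paper A description of discrete
series for semisimple symmetric spaces \jour Adv. Stud. Pure Math.
\vol 4 \yr 1984 \pages 331--390 \endref

\ref \key Vo88 \by D.Vogan \paper Irreducibility of discrete series
representations for semisimple symmetric spaces \jour Adv. Stud. Pure
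Math. \vol 14 \yr 1988 \pages 191--221 \endref

\ref \key Wo95 \by H.-W.Wong \paper Dolbeault cohomological realization
of Zuckerman modules associated with finite rank representations
\jour J. Funct. Anal. \vol 129 \yr 1995 \pages 428--454 \endref

\endRefs
\enddocument
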